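\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[top=3cm,left=2.5cm,right=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\dc}{\mathrm{d}^c}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gb}{\overline{\Gamma}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A Lusin property of $m$-subharmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an $m$-subharmonic function agrees, outside a set of measure at most $c/k^m$, with a function whose Levi form is bounded below by $-k$. This holds on every compact K\"ahler manifold of unit volume, with $c$ depending only on the dimension. It also holds locally in $\C^n$ for bounded functions, and for all functions if $k^m$ is replaced by $k^p$ with $p<m$. We deduce that the negative part of the Levi form lies in $L^p_{loc}$ for every $p<m$, and we obtain the sharp Skoda type theorem for Hessian masses with H\"older continuous potential.
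\end{abstract}

\section{Introduction and main results}

Throughout the paper $m$ and $n$ are integers with $2\le m<n$, $\Omega$ denotes an open set in $\C^n$ and $\beta=\ddc|z|^2$. A smooth function $u$ on $\Omega$ is \emph{$m$-subharmonic} ($m$-s.h.) when
$$(\ddc u)^j\wedge\beta^{n-j}\ge0,\qquad j=1,\dots,m.$$
A locally integrable subharmonic function is $m$-s.h.\ when its regularizations by convolution are, see \cite{blocki}. The values $m=1$ and $m=n$ would give the subharmonic and the plurisubharmonic (p.s.h.) functions.

Every p.s.h.\ function is $m$-s.h. The model of an $m$-s.h.\ function which is not p.s.h.\ is the fundamental solution
$$G(z)=-|z|^{2-2n/m}.$$
The least eigenvalue of its Levi form is $-(n/m-1)^2|z|^{-2n/m}$. It is smaller than $-k$ on a ball whose volume is a constant times $k^{-m}$.

Ancona and Kaufmann \cite{AK} proved two properties of p.s.h.\ functions. The first extends Skoda's integrability theorem \cite{skoda} to Monge-Amp\`ere masses with H\"older continuous potential, following \cite{DNS}. The second is of Lusin type: a p.s.h.\ function becomes $k$-Lipschitz once a set of measure $O(k^{-2})$ is removed. One would like to know how much of this theory survives for $m<n$ and, more basically, how far an $m$-s.h.\ function can be from being p.s.h.

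B\l ocki \cite{blocki} conjectured that $G$ is the worst case for integrability, that is, that $m$-s.h.\ functions belong to $L^q_{loc}$ for $q<nm/(n-m)$. After partial results in \cite{DK14} and \cite{AC}, this was recently proved in \cite{opt}. Harvey and Lawson \cite{HL} showed that the singularities which are at least as strong as a fixed multiple of $G$ form a discrete set. Chu and McCleerey \cite{CM} found a Siu type rigidity along submanifolds of codimension less than $m$. These results concern the size of the function. For second derivatives, the general result known to us uses only subharmonicity: by the theory of Calder\'on and Zygmund \cite{CZ}, $u$ agrees with a function of $\mathcal C^{1,1}$ norm $k$ outside a set of measure $O(k^{-1})$. The example $\log|z_1|$ shows that this rate cannot be improved for any $m$.

Our main result says that the rate improves all the way to that of $G$ if we ask only for a lower bound on the Levi form. Thus an $m$-s.h.\ function is plurisubharmonic, up to a quadratic term, outside a small set.

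\begin{theorem}\label{thm:local}
Let $u\in L^1(\Omega)$ be $m$-s.h., let $B$ be a ball relatively compact in $\Omega$ and let $1\le p<m$. Then for every $k>0$ there is a function $v$ on $B$ such that

(i) $v+k|z|^2$ is plurisubharmonic,

(ii) $|B\cap\{u\ne v\}|\le C\,k^{-p}\,\|u\|_{L^1(\Omega)}^p$,

\noindent where $C$ depends only on $B$, $\Omega$ and $p$. If $u$ is bounded, then (ii) holds with $p=m$ and with $\|u\|_{L^\infty(\Omega)}$ in place of $\|u\|_{L^1(\Omega)}$.
\end{theorem}

On a compact manifold the exponent $m$ is reached for all functions, and the constant is independent of the geometry. The definitions are given in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:global}
Let $u$ be an $(\omega,m)$-s.h.\ function on a compact connected K\"ahler manifold $(X,\omega)$ of dimension $n$. Then for every $k>0$ there is a $k\omega$-p.s.h.\ function $v$ on $X$ such that
$$\int_{\{u\ne v\}}\omega^n\le\frac{C_n}{k^m}\int_X\omega^n,$$
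where $C_n$ depends only on $n$.
\end{theorem}

The Levi form of an $m$-s.h.\ function is a priori only a measure. The next result shows that its negative part is much better.

\begin{theorem}\label{thm:levi}
(i) If $u$ is $m$-s.h.\ on $\Omega$, there is a function $f\ge0$, belonging to $L^p_{loc}(\Omega)$ for every $1\le p<m$, such that $\ddc u+f\beta\ge0$.

(ii) In the situation of Theorem \ref{thm:global} there is a function $f\ge0$ such that $\ddc u+f\omega\ge0$ and $\int_{\{f>k\}}\omega^n\le C_nk^{-m}\int_X\omega^n$ for every $k>0$.
\end{theorem}

In none of these theorems can the exponent be larger than $m$ (Remark \ref{rmk:sharp}). Theorem \ref{thm:levi} also explains B\l ocki's number $nm/(n-m)$: it is the Sobolev exponent of $W^{2,m}$ in $\R^{2n}$. Indeed, we shall see that $u$ divided by one plus the Newton potential of $f$ is exponentially integrable. This gives the following counterpart, with the optimal exponent, of the integrability theorem of \cite{AK}.

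\begin{theorem}\label{thm:skoda}
Let $\phi$ be an $\alpha$-H\"older continuous $m$-s.h.\ function on $\Omega$, $0<\alpha\le1$, and let $\mu=(\ddc\phi)^m\wedge\beta^{n-m}$. Then every $m$-s.h.\ function on $\Omega$ belongs to $L^q_{loc}(\mu)$ for
$$1\le q<m+\frac{m^2\alpha}{2(n-m)}.$$
\end{theorem}

The approximating function $v$ is built in two steps. An obstacle problem first replaces $u$ by a function $g$ whose Hessian density is at most $k^m$. This is a nonlinear form of partial balayage \cite{GS}. The idea of using an obstacle problem in place of the Calder\'on-Zygmund decomposition appears, for Riesz transforms, in \cite{OSS}. We then approximate a p.s.h.\ envelope of $g$ by Berman's method \cite{berman}, and count the Monge-Amp\`ere mass with the help of an inequality between elementary symmetric functions (Lemma \ref{lem:key}). For unbounded functions in a domain we also need a bound on the Hessian mass of the regularizations of $u$. It comes from a blow-up argument in the spirit of the Liouville theorem of Dinew and Ko\l odziej \cite{DK17}. The results of \cite{opt} are not used.

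\section{Preliminary material}\label{sec:prelim}

On a K\"ahler manifold $(X,\omega)$ we write $|E|=\int_E\omega^n$, and functions are integrated against $\omega^n$ unless another measure is shown. In $\C^n$ we take $\omega=\beta$ and $B_r=B(0,r)$. A function $v$ is \emph{$k\omega$-p.s.h.} if $v+k\varphi$ is p.s.h.\ for every local potential $\varphi$ of $\omega$. The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{The Hessian cones}

Let $\sigma_j$ be the $j$-th elementary symmetric function on $\R^n$, with $\sigma_0=1$, and let $(\lambda|i)$ be the vector $\lambda$ with its $i$-th entry deleted. Put $\Gamma_m=\{\sigma_1>0,\dots,\sigma_m>0\}$. Its closure is $\Gb_m=\{\sigma_1\ge0,\dots,\sigma_m\ge0\}$. We use the same notation for a real $(1,1)$-form $A$ through its eigenvalues with respect to $\omega$, so that $\sigma_j(A)\,\omega^n=\binom nj A^j\wedge\omega^{n-j}$.

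The following facts are standard \cite{garding,blocki}. The set $\Gamma_m$ is a convex cone containing the positive definite forms, and $\lambda\in\Gamma_m$ implies $(\lambda|i)\in\Gamma_{m-1}$. If $A_1,\dots,A_m\in\Gb_m$, then
$$A_1\wedge\dots\wedge A_m\wedge\omega^{n-m}\ge0.$$
In particular, this product does not decrease when an element of $\Gb_m$ is added to one of the factors. Moreover, $A_1\wedge\dots\wedge A_j\wedge\omega^{n-j-1}$ is a positive form for $j<m$.

Let $\lambda\in\Gb_m$ be ordered so that $\lambda_1\ge\dots\ge\lambda_n$. Deleting the first $m-1$ entries gives $\lambda_m+\dots+\lambda_n\ge0$. We also have $\sigma_{m-1}(\lambda)\ge\lambda_1\sigma_{m-2}(\lambda|1)$, and this can be iterated. Hence
\begin{equation}\label{eq:cone}
\lambda_m\ge0,\qquad \lambda_n\ge-(n-m)\lambda_m,\qquad \sigma_{m-1}(\lambda)\ge\lambda_1\cdots\lambda_{m-1}.
\end{equation}

\begin{lemma}\label{lem:key}
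There are constants $C_1,C_2>0$, depending only on $n$, such that the function $D=C_1\sigma_m-C_2\sigma_{m+1}$ has the following properties at every $\lambda\in\Gamma_m$ with $\sigma_m(\lambda)\le1$:

(i) $D(\lambda)\ge0$;

(ii) if $\lambda_i\ge-1$ for all $i$, then $\prod_{i=1}^n(1+\lambda_i)\le\sum_{j=0}^m\sigma_j(\lambda)+D(\lambda)$.
\end{lemma}

\begin{proof}
{\bf A.} Order $\lambda$ as above and put $Q=\lambda_1\cdots\lambda_{m-1}$ and $\ell=\max(-\lambda_n,0)$. By \eqref{eq:cone}, $|\lambda_i|\le n\lambda_m$ for $i\ge m$. Estimating each monomial, we get
\begin{equation}\label{eq:monomials}
|\sigma_j|\le CQ\lambda_m^{j-m+1}\quad(j\ge m),\qquad \sigma_m\ge Q\lambda_m-CQ\ell.
\end{equation}
We claim that, for some $c=c(n)>0$, one of the following holds:
$$\text{(I)}\quad \sigma_m\ge cQ\lambda_m,\qquad\qquad \text{(II)}\quad \ell\ge c\lambda_m\ \text{ and }\ \sigma_{m+1}\le-cQ\lambda_m^2.$$

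Suppose that $\sigma_m<c_0Q\lambda_m$, with $c_0\le1/2$ to be chosen. By \eqref{eq:monomials}, $\ell\ge c_1\lambda_m$ with $c_1=c_1(n)>0$. Let $s_j=\sigma_j(\lambda|n)$, so that $\sigma_j=s_j-\ell s_{j-1}$. Then $s_{m-1}\ge\sigma_{m-1}\ge Q$ and $s_m=\sigma_m+\ell s_{m-1}\ge\ell Q$. Newton's inequality $s_{m+1}s_{m-1}\le\frac m{m+1}s_m^2$ gives
$$\sigma_{m+1}\le s_m\Big(\frac m{m+1}\,\frac{s_m}{s_{m-1}}-\ell\Big)=\frac{s_m}{m+1}\Big(\frac{m\sigma_m}{s_{m-1}}-\ell\Big).$$
If $c_0\le c_1/(2m)$, the last bracket is at most $-\ell/2$. Thus $\sigma_{m+1}\le-Q\ell^2/(2m+2)$, and (II) holds.

{\bf B.} In case (I) we have $\lambda_m^m\le Q\lambda_m\le1/c$, so \eqref{eq:monomials} gives $|\sigma_j|\le C'\sigma_m$ for all $j>m$. In case (II) we have $\sigma_{m+1}<0$. If in addition $\ell\le1$, then $\lambda_m\le1/c$ and $|\sigma_j|\le-C'\sigma_{m+1}$ for all $j>m$. Here $C'$ depends only on $n$. Since $\prod(1+\lambda_i)=\sum_{j=0}^n\sigma_j$, we may take $C_2=nC'$ and $C_1=(n+C_2)C'$.
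\end{proof}

\begin{lemma}\label{lem:elliptic}
If $\lambda\in\Gb_m$ has a negative entry, then $\sigma_{m-1}(\lambda|i)>0$ for every $i$.
\end{lemma}

\begin{proof}
Suppose that $\sigma_{m-1}(\lambda|i)=0$. Then $\sigma_m(\lambda|i)=\sigma_m(\lambda)\ge0$, so $(\lambda|i)\in\Gb_m$. By \eqref{eq:cone} applied to $(\lambda|i)$, this vector has at most $m-2$ positive entries. Hence $\lambda_m\le0$ once $\lambda$ is ordered, and \eqref{eq:cone} gives $\lambda_n\ge0$, a contradiction.
\end{proof}

\subsection{Regularization and Hessian masses}

Fix a smooth radial function $\zeta\ge0$ of Lebesgue integral $1$, positive on $B_1$ and zero elsewhere. Let $\zeta_r(z)=r^{-2n}\zeta(z/r)$ and $u_r=u*\zeta_r$. If $u$ is $m$-s.h., then $u_r$ decreases to $u$ as $r\downarrow0$, and the average of $\ddc u$ against any nonnegative test function lies in $\Gb_m$. For $K$ compact in $\Omega$ and $r$ small, subharmonicity and Jensen's formula give
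\begin{equation}\label{eq:jensen}
\sup_K|u_r|\le Cr^{-2n}\|u\|_{L^1(\Omega)},\qquad \int_K(u_r-u)\le Cr^2\|u\|_{L^1(\Omega)}.
\end{equation}

Let $w$ be smooth and $m$-s.h., let $\chi$ be a test function and let $1\le j\le m$. An integration by parts gives
\begin{equation}\label{eq:parts}
\int\chi\,\sigma_j(\ddc w)\le C\|\chi\|_{\mathcal C^2}\int_{\operatorname{supp}\chi}|w|\,\sigma_{j-1}(\ddc w).
\end{equation}
Suppose that $w<0$ on $B(x,2r)$. Applying \eqref{eq:parts} $j$ times to a smooth convex truncation of $w$, we obtain the Chern-Levine-Nirenberg inequality
\begin{equation}\label{eq:cln}
\int_{B(x,r)\cap\{w\ge-t\}}\sigma_j(\ddc w)\le C\,t^j\,r^{2n-2j},\qquad t>0.
\end{equation}
For a continuous $m$-s.h.\ function $\phi$, the Hessian mass $(\ddc\phi)^m\wedge\beta^{n-m}$ is the weak limit of the Hessian masses of the $\phi_r$ \cite{blocki}.

On a compact K\"ahler manifold, a smooth function $u$ is \emph{$(\omega,m)$-s.h.} if $\omega+\ddc u\in\Gb_m$. By \cite{LN}, the general $(\omega,m)$-s.h.\ functions are the integrable decreasing limits of smooth ones, and this is all that we use about them.

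\subsection{Hessian equations}\label{sec:equations}

We treat two settings at the same time.

\emph{The compact case.} $(X,\omega)$ is a compact connected K\"ahler manifold and $A_g=\omega+\ddc g$.

\emph{The ball.} $X=\{\rho\le0\}$ with $\rho=|z|^2-R_0^2$, $\omega=\beta$ and $A_g=\ddc g$. We consider only smooth functions $g$ on $X$ that vanish on $\partial X$.

A smooth function $g$ is \emph{admissible} if $A_g\in\Gamma_m$ everywhere on $X$. On the ball, admissible functions are nonpositive.

On the ball we can write $g=a_g\rho$ with $a_g$ smooth. The forms $\dc g$ and $\ddc g$ restrict on $\partial X$ to $a_g\dc\rho$ and $a_g\beta+\mathrm da_g\wedge\dc\rho$. Let $dS$ be the positive measure $\dc\rho\wedge\beta^{n-1}$ on $\partial X$. By Stokes' formula,
\begin{equation}\label{eq:stokes}
\int_X\sigma_j(A_g)=\binom nj\int a_g^j\,dS,\qquad 0\le j\le n.
\end{equation}
The same formula holds in the compact case with $a_g\equiv1$ and $dS=\omega^n$. In both cases $a_g\ge0$ if $g$ is admissible, and $g\le g'$ implies $a_g\ge a_{g'}$.

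We need two known existence theorems.

\begin{theorem}\label{thm:existence}
Let $h$ be a smooth function on $X$.

(i) (\cite{DK17,KN} in the compact case, \cite{li} on the ball.) Let $\nu>0$ in the compact case and $\nu=0$ on the ball. There is an admissible $g$ with $\log\sigma_m(A_g)=\nu g+h$.

(ii) (\cite{aubin,yau} in the compact case, \cite{CKNS} on the ball.) For $\kappa,\eps>0$ there is a smooth $v$ with $\kappa\omega+A_v>0$ and $(\kappa\omega+A_v)^n=e^{v/\eps+h}\omega^n$.
\end{theorem}

\section{Approximation of $m$-s.h.\ functions}

In this section we prove Theorem \ref{thm:global}. It follows from the next estimate, which holds in both settings of Section \ref{sec:equations}.

\begin{theorem}\label{thm:apriori}
Let $u$ be admissible and let $M=\int_X\sigma_m(A_u)$. For all $\kappa,\eps>0$ there is a smooth function $v$ with $\kappa\omega+A_v>0$ and
$$|\{|u-v|>\eps\}|\le C_n\,\frac M{\kappa^m},$$
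where $C_n$ depends only on $n$. On the ball we can take $v\le0$.
\end{theorem}

\begin{proof}
We may assume that $u\le0$. In the compact case $M=\binom nm|X|$, so $v=0$ works if $\kappa^m<16\binom nm$. In that case we therefore assume $\kappa^m\ge16\binom nm$.

{\bf A.} We first bound the Hessian density. Choose a smooth nondecreasing function $\theta$ on $\R$ which equals $\log(\kappa^m/4)$ on $[\eps,\infty)$, and equals a constant smaller than $\min_X\log\sigma_m(A_u)-1$ on $(-\infty,0]$. Let $\nu=0$ on the ball and $\nu=1/(2\|u\|_\infty+2\eps)$ in the compact case. By Lemma \ref{lem:penalized} below, there is an admissible $g$ with
\begin{equation}\label{eq:penalized}
|\log\sigma_m(A_g)-\nu g-\theta(g-u)|\le1/2.
\end{equation}

At a negative minimum of $g-u$ we would have $A_g\ge A_u$ and $g<0$. This contradicts \eqref{eq:penalized}, so $g\ge u$. In the compact case, $\sigma_m(A_g)\le\binom nm\le\kappa^m/16$ at a maximum point of $g$, and \eqref{eq:penalized} forces $g<\eps$ there. Hence $|\nu g|\le1/2$ in both cases, and \eqref{eq:penalized} gives
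$$\sigma_m(A_g)\le\kappa^m\ \text{ on }X,\qquad \sigma_m(A_g)\ge\kappa^m/16\ \text{ on }\{g\ge u+\eps\}.$$
Since $g\ge u$, formula \eqref{eq:stokes} shows that $\int\sigma_m(A_g)\le M$. Consequently
\begin{equation}\label{eq:first-set}
|\{g\ge u+\eps\}|\le16M/\kappa^m.
\end{equation}

{\bf B.} We now approximate $g$ from below. With $D$ as in Lemma \ref{lem:key}, put
$$\Phi=\kappa^n\Big(\sum_{j=0}^m\sigma_j(A_g/\kappa)+D(A_g/\kappa)\Big).$$
This function is smooth. Since $\sigma_m(A_g/\kappa)\le1$, the lemma shows that $\Phi\ge\kappa^n$ on $X$, and that $(\kappa\omega+A_g)^n\le\Phi\,\omega^n$ at every point where $\kappa\omega+A_g\ge0$. By Theorem \ref{thm:existence}(ii) we can solve
\begin{equation}\label{eq:MA}
(\kappa\omega+A_v)^n=e^{(v-g)/\eps}\,\Phi\,\omega^n,\qquad \kappa\omega+A_v>0.
\end{equation}
At a positive maximum of $v-g$ we would have $0<\kappa\omega+A_v\le\kappa\omega+A_g$, and therefore $(\kappa\omega+A_v)^n\le\Phi\,\omega^n$. This contradicts \eqref{eq:MA}. So $v\le g$, and in particular $v\le0$ on the ball.

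{\bf C.} We compare the total masses. Since $a_v\ge a_g\ge0$, formula \eqref{eq:stokes} gives
$$\int_X(\kappa\omega+A_v)^n=\sum_{j=0}^n\kappa^{n-j}\int_X\sigma_j(A_v)\ge\sum_{j=0}^m\kappa^{n-j}\int_X\sigma_j(A_g).$$
The same formula shows that $\int\sigma_{m+1}(A_g)\ge0$, although the integrand has no sign. Hence
$$\int_X\Phi\le\sum_{j=0}^m\kappa^{n-j}\int_X\sigma_j(A_g)+C_1\kappa^{n-m}M.$$
Subtracting and using \eqref{eq:MA}, we get
$$\int_X\big(1-e^{(v-g)/\eps}\big)\Phi\le C_1\kappa^{n-m}M.$$
The integrand is nonnegative, and it is at least $\kappa^n/2$ where $v<g-\eps$. Thus
\begin{equation}\label{eq:second-set}
|\{v<g-\eps\}|\le2C_1M/\kappa^m.
\end{equation}
Outside the sets in \eqref{eq:first-set} and \eqref{eq:second-set}, both $u$ and $v$ lie in $[g-\eps,g]$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
For $k\le2$ take $v=0$. For $k>2$ put $\kappa=k-1\ge k/2$. Let $u^j$ be smooth $(\omega,m)$-s.h.\ functions decreasing to $u$. The functions $(1-1/j)u^j$ are admissible, and for each of them $M=\binom nm|X|$. Apply Theorem \ref{thm:apriori} to them with $\eps=1/j$, and then apply Lemma \ref{lem:limit} below.
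\end{proof}

\subsection{Auxiliary lemmas}

The first lemma produces smooth approximate solutions of the penalized obstacle problem from Theorem \ref{thm:existence}(i).

\begin{lemma}\label{lem:penalized}
Let $u$ be smooth on $X$, let $\nu$ be as in Theorem \ref{thm:existence}(i), and let $\theta$ be a smooth function on $\R$ with $|\theta|\le L$ and $0\le\theta'\le L$. Then \eqref{eq:penalized} holds for some admissible $g$.
\end{lemma}

\begin{proof}
All norms are sup norms. For $0\le s\le1$ put
$$\mathcal L_sg=\log\sigma_m(A_g)-\nu g-s\,\theta(g-u).$$

{\bf A.} We claim that there is a constant $\Lambda$, independent of $s$, such that
\begin{equation}\label{eq:comparison}
\|g_1-g_2\|\le\Lambda\|\mathcal L_sg_1-\mathcal L_sg_2\|
\end{equation}
for all admissible $g_1,g_2$ with $\|\mathcal L_sg_i\|\le L+1$. In the compact case, $\mathcal L_sg_2-\mathcal L_sg_1\ge\nu(g_1-g_2)$ at a positive maximum of $g_1-g_2$. So we can take $\Lambda=1/\nu$.

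On the ball we have $\sigma_m(A_{g_i})\le e^{2L+1}$, so $C\rho\le g_i\le0$ by the maximum principle. Let $\|\mathcal L_sg_1-\mathcal L_sg_2\|<b\le2L+3$. At a positive maximum of $e^{b/m}g_1-g_2$ we would have $g_1>g_2$ and $b+\log\sigma_m(A_{g_1})\le\log\sigma_m(A_{g_2})$. This gives $\mathcal L_sg_2-\mathcal L_sg_1\ge b$, which is impossible. Hence $g_1-g_2\le(e^{b/m}-1)|g_1|\le\Lambda b$. The claim follows by symmetry.

{\bf B.} Let $(P_s)$ be the following statement: for every smooth $h$ with $\|h\|\le(1-s)L$ and every $\eta\in(0,1)$, there is an admissible $g$ with $\|\mathcal L_sg-h\|\le\eta$. Theorem \ref{thm:existence}(i) gives $(P_0)$, and we want $(P_1)$.

Assume $(P_s)$. Let $0<\tau\le\min(1-s,1/(2\Lambda L))$ and $\|h\|\le(1-s-\tau)L$. Starting from any admissible $g_0$, choose admissible functions $g_j$ with
$$\|\mathcal L_sg_{j+1}-h-\tau\,\theta(g_j-u)\|\le\eta.$$
By \eqref{eq:comparison}, $\|g_{j+2}-g_{j+1}\|\le\frac12\|g_{j+1}-g_j\|+2\Lambda\eta$. For large $j$ we therefore have $\|g_{j+1}-g_j\|\le5\Lambda\eta$, and then $\|\mathcal L_{s+\tau}g_{j+1}-h\|\le4\eta$. Since $\eta$ is arbitrary, $(P_{s+\tau})$ holds. We reach $s=1$ in finitely many steps.
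\end{proof}

\begin{lemma}\label{lem:limit}
Let $Y$ be a compact connected K\"ahler manifold or an open ball. Let $u^j$ be measurable functions converging almost everywhere on $Y$ to a finite limit $u$. Let $v^j$ be $k\omega$-p.s.h.\ functions, nonpositive in the case of the ball, such that $|\{|u^j-v^j|>\eps_j\}|\le b$, where $\eps_j\to0$. Then $|\{u\ne v\}|\le b$ for some $k\omega$-p.s.h.\ function $v$.
\end{lemma}

\begin{proof}
If $b\ge|Y|$, take $v=0$. Otherwise no subsequence of $|v^j|$ tends to infinity in measure. By the compactness theorem for p.s.h.\ functions \cite[Theorem 3.2.12]{hormander}, applied to $v^j-\sup v^j$ in the compact case, a subsequence of $v^j$ converges in $L^1_{loc}$ and almost everywhere to a $k\omega$-p.s.h.\ function $v$. Almost every point of $\{u\ne v\}$ lies in $\{|u^j-v^j|>\eps_j\}$ for all large $j$ in this subsequence. We conclude by Fatou's lemma.
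\end{proof}

\section{Regularity of $m$-s.h.\ functions}

We now prove Theorems \ref{thm:local} and \ref{thm:levi}. To use Theorem \ref{thm:apriori}, we must change $u$ on a small set so that it acquires zero boundary values and a controlled Hessian mass. This is easy for bounded functions. The general case rests on the following fact: when the averages of $u$ decay at a definite rate, a regularization of $u$ carries Hessian mass.

\begin{lemma}\label{lem:well}
For every $\gamma>0$ there are $R\ge2$ and $c>0$ with the following property. If $u$ is a negative $m$-s.h.\ function on $B(x,2Rr)$ and $|u_{2r}(x)|\le2^{-\gamma}|u_r(x)|$, then
$$\sigma_m(\ddc u_{Rr})\ge c\,\big(r^{-2}|u_r(x)|\big)^m\quad\text{on }B(x,r).$$
\end{lemma}

\begin{proof}
{\bf A.} By scaling we may take $x=0$, $r=1$ and $u_1(0)=-1$. Suppose that the lemma fails. Then for every integer $R\ge2$ there are a function $u^R$ satisfying the hypotheses and a point $y_R\in B_1$ at which $\sigma_m(\ddc u^R_R)\le e^{-R}$. A subsequence of $u^R$ converges in $L^1_{loc}(\C^n)$ to an $m$-s.h.\ function $U\le0$. It is not constant, because $U_1(0)=-1$ and $U_2(0)\ge-2^{-\gamma}$.

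Fix $s\ge1$. For $R\ge2s+2$ we have $\zeta_s(z)\le CR^{2n}\zeta_R(y_R-z)$ for all $z$. Hence
$$CR^{2n}\,\ddc u^R_R(y_R)-\ddc u^R_s(0)\in\Gb_m.$$
It follows that $\sigma_m(\ddc u^R_s(0))\le CR^{2nm}e^{-R}$. In the limit,
\begin{equation}\label{eq:degenerate}
\sigma_m(\ddc U_s(0))=0\qquad\text{for all }s\ge1.
\end{equation}

{\bf B.} A p.s.h.\ function on $\C^n$ which is bounded above is constant, so $U$ is not p.s.h. Hence, for some $\eta>0$ and $y\in\C^n$, the form $A=\ddc U_\eta(y)\in\Gb_m$ has a negative eigenvalue. By Lemma \ref{lem:elliptic}, the constant coefficient operator
$$Pw=\ddc w\wedge A^{m-1}\wedge\beta^{n-m}/\beta^n$$
is elliptic. Moreover, $PU$ is a nonnegative measure.

Let $s\ge1$ be larger than $|y|+\eta$. Comparing kernels as in part A, we find $C_s$ such that $C_s\ddc U_s(0)-A\in\Gb_m$. By the monotonicity of mixed products and \eqref{eq:degenerate}, we get $PU_s(0)=0$. Since $\zeta_s>0$ on $B_s$ and $s$ is arbitrarily large, $PU=0$ on $\C^n$. After a linear change of variables, $U$ is thus harmonic and bounded above. So it is constant, a contradiction.
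\end{proof}

In the next two statements $\Omega$ is bounded, $K\subset\Omega$ is compact and $0<\eps<1$. We denote by $\mathcal F$ the set of negative $m$-s.h.\ functions on $\Omega$ with $\|u\|_{L^1(\Omega)}\le1$. We let $R$ be the number given by Lemma \ref{lem:well} for $\gamma=\eps/(4nm)$, and we put
$$\mathcal D_\delta=\{2^j\delta\,:\,j=0,1,2,\dots\text{ and }2^j\delta\le\delta^{\eps/(4n)}\}.$$
The constants, and the meaning of ``$\delta$ small'', depend only on $K$, $\Omega$ and $\eps$.

\begin{lemma}\label{lem:scale}
Let $u\in\mathcal F$, let $\delta$ be small, and let $x\in K$ satisfy $|u_\delta(x)|\ge\delta^{-\eps}$. Then there is $r=r(x)\in\mathcal D_\delta$ such that
$$\big(r^{-2}|u_\delta(x)|\big)^m\le C\,\delta^{-\eps/(4n)}\,\sigma_m(\ddc u_{Rr})\quad\text{on }B(x,r).$$
\end{lemma}

\begin{proof}
Some $r\in\mathcal D_\delta$ satisfies $|u_{2r}(x)|\le2^{-\gamma}|u_r(x)|$. Indeed, suppose not, and let $s$ be twice the largest element of $\mathcal D_\delta$. Then $|u_s(x)|\ge(\delta/s)^\gamma|u_\delta(x)|\ge\delta^{\gamma-\eps}$, while \eqref{eq:jensen} gives $|u_s(x)|\le C\delta^{-\eps/2}$. This is impossible for small $\delta$.

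For the smallest such $r$ we have $|u_r(x)|\ge\delta^\gamma|u_\delta(x)|$. Now apply Lemma \ref{lem:well}, noting that $m\gamma=\eps/(4n)$.
\end{proof}

\begin{proposition}\label{prop:mass}
For $u\in\mathcal F$ and $\delta$ small we have $\int_K\sigma_m(\ddc u_\delta)\le C\delta^{-m\eps}$.
\end{proposition}

\begin{proof}
By covering and scaling, it is enough to treat $K=\overline B_1$ and $\Omega=B_{10}$. For $0<\delta\le1$ put
$$M(\delta)=\sup\Big\{\int_{B_1}\sigma_m(\ddc u_s)\,:\,u\in\mathcal F,\ \delta\le s\le1\Big\}.$$
This quantity is finite and nonincreasing in $\delta$. If $u\in\mathcal F$ and $x_0\in B_3$, then the function $z\mapsto4^{-n}u(x_0+z/2)$ belongs to $\mathcal F$. Covering $B_3$ by balls of radius $1/2$, we deduce that
\begin{equation}\label{eq:larger}
\int_{B_3}\sigma_m(\ddc u_s)\le CM(\delta)\qquad\text{for }\delta\le s\le1/2.
\end{equation}

Let $\delta$ be small and let $w=u_\delta$. By \eqref{eq:parts},
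$$\int_{B_1}\sigma_m(\ddc w)\le C\int_{B_2}|w|\,\sigma_{m-1}(\ddc w).$$
By \eqref{eq:cln}, the set $\{w\ge-\delta^{-\eps}\}$ contributes at most $C\delta^{-m\eps}$ to the right-hand side. By \eqref{eq:jensen}, the rest of $B_2$ is the union of $O(\log(1/\delta))$ sets $E_t=B_2\cap\{-2t\le w<-t\}$ with $t\ge\delta^{-\eps}$.

Apply Lemma \ref{lem:scale} on $\overline B_2$. For fixed $t$ and $r\in\mathcal D_\delta$, choose a maximal $r$-separated family of points $x_i\in E_t$ with $r(x_i)=r$. The balls $B(x_i,r)$ have bounded overlap, and they cover all the points $x\in E_t$ with $r(x)=r$. Using \eqref{eq:cln}, Lemma \ref{lem:scale} and \eqref{eq:larger} in turn, we get
\begin{align*}
\sum_i\int_{E_t\cap B(x_i,r)}|w|\,\sigma_{m-1}(\ddc w)&\le C\sum_it^mr^{2n-2m+2}\\
&\le Cr^2\delta^{-\eps/(4n)}\sum_i\int_{B(x_i,r)}\sigma_m(\ddc u_{Rr})\\
&\le C\delta^{\eps/(4n)}M(\delta).
\end{align*}
In the last step we also used $r^2\le\delta^{\eps/(2n)}$. There are $O(\log^2(1/\delta))$ pairs $(t,r)$. Hence there is $\delta_0>0$ such that
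$$\int_{B_1}\sigma_m(\ddc u_\delta)\le C\delta^{-m\eps}+\tfrac12M(\delta)\qquad\text{for }\delta\le\delta_0.$$
Apply this at every scale $s\in[\delta,\delta_0]$, and bound the scales $s\ge\delta_0$ by the constant $M(\delta_0)$. We obtain $M(\delta)\le C\delta^{-m\eps}+\frac12M(\delta)$, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
{\bf A.} We may assume that $B$ is centered at the origin. Shrink $\Omega$ to a concentric ball, subtract a constant from $u$ and use homogeneity. This reduces the problem to the case $u\in\mathcal F$, or to the case $-1\le u<0$ for the last assertion. We may assume that $k$ is large, since otherwise $v=0$ works.

We may also assume that $u$ is smooth with $\ddc u\in\Gamma_m$. Indeed, by Lemma \ref{lem:limit} it is enough to treat the functions $u_\eta+\eta|z|^2$, for small $\eta$, on a slightly smaller ball. For these it suffices to find, for each $\eps'>0$, a nonpositive $k\beta$-p.s.h.\ function $v$ such that $B\cap\{|u-v|>\eps'\}$ has the required measure.

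Fix a closed concentric ball $X\subset\Omega$ containing $\overline B$ in its interior, and let $\psi$ be admissible on $X$. Since $u<0=\psi$ on $\partial X$, a regularized maximum $\tilde u$ of $u$ and $\psi$ can be chosen equal to $\psi$ near $\partial X$ and equal to $u$ on $\{u\ge\psi+1\}$. It is admissible, and by \eqref{eq:stokes} it has the same total Hessian mass as $\psi$. Theorem \ref{thm:apriori}, applied to $\tilde u$ with $\kappa=k$, gives a nonpositive $k\beta$-p.s.h.\ function $v$ with
\begin{equation}\label{eq:reduction}
|B\cap\{|u-v|>\eps'\}|\le|B\cap\{u<\psi+1\}|+\frac C{k^m}\int_X\sigma_m(\ddc\psi).
\end{equation}
If $-1\le u<0$, take for $\psi$ a fixed multiple of $\rho$ with $\psi\le-2$ on $B$. This proves the last assertion of the theorem.

{\bf B.} In general, put $\eps=(m-p)/m^2$ and $\delta=k^{-m/2}$. By Theorem \ref{thm:existence}(i) there is an admissible $\psi$ with
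$$\sigma_m(\ddc\psi)=C_0\Big(\delta^{-m\eps}+\delta^{-\eps/(4n)}\sum_{r\in\mathcal D_\delta}\sigma_m(\ddc u_{Rr})\Big),$$
where $C_0$ is a large constant independent of $u$ and $k$. Proposition \ref{prop:mass} gives
$$\int_X\sigma_m(\ddc\psi)\le C\delta^{-2m\eps}=Ck^{m-p}.$$

We claim that $\psi\le u_\delta-2$ on $B$. Suppose that $\sigma_m(\ddc\psi)>\binom nm(b/r^2)^m$ on a ball $B(x,r)\subset X$. Then $\psi-b(r^{-2}|z-x|^2-1)$ has no interior maximum in this ball, and it is nonpositive on its boundary. So $\psi(x)\le-b$. Now let $x\in B$.

If $|u_\delta(x)|\ge\delta^{-\eps}$, Lemma \ref{lem:scale} lets us apply this with $r=r(x)$ and $b=3|u_\delta(x)|$. Otherwise we apply it with $r=\operatorname{dist}(B,\partial X)$ and $b=3\delta^{-\eps}$. Both choices are allowed when $C_0$ is large enough, and both give the claim.

It follows that $B\cap\{u<\psi+1\}$ is contained in $B\cap\{u_\delta-u>1\}$. By \eqref{eq:jensen}, this set has measure at most $C\delta^2=Ck^{-m}$. The right-hand side of \eqref{eq:reduction} is therefore at most $Ck^{-p}$.
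\end{proof}

To pass to the Levi form we use the following observation.

\begin{lemma}\label{lem:touch}
If $u$ is smooth and $v$ is $k\omega$-p.s.h., then $\ddc u\ge-k\omega$ at almost every point of $Z=\{u=v\}$.
\end{lemma}

\begin{proof}
Take local coordinates centered at a density point of $Z$ that belongs to $Z$. Let $w=\max(v-u,0)$, so that $w+C|z|^2$ is p.s.h.\ near $0$. Put $S(r)=\sup_{B_r}w$, and let $d(r)$ be the proportion of $B_r$ not in $Z$. For $0<\eta\le1$, the mean value inequality on balls of radius $\eta r$ gives
$$S(r)\le(2/\eta)^{2n}\,d(2r)\,S(2r)+C\eta^2r^2.$$
Recall that $d(r)\to0$. Taking $\eta=1$ and iterating, we get $S(r)=O(r^2)$. Taking then $\eta$ arbitrarily small, we get $S(r)=o(r^2)$.

Thus $v\le u+o(|z|^2)$, with equality at $0$. Let $\varphi$ be a local potential of $\omega$. The mean value inequality for $v+k\varphi$ on small circles centered at $0$ now yields $\ddc(u+k\varphi)(0)\ge0$.
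\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:levi}]
Let $u^j$ be smooth $m$-s.h.\ (respectively $(\omega,m)$-s.h.) functions decreasing to $u$; in case (i) they are defined on sets exhausting $\Omega$. Let $f_j\ge0$ be the least function with $\ddc u^j+f_j\omega\ge0$. By Lemma \ref{lem:touch}, the measure of $\{f_j>k\}$ obeys the bounds of Theorems \ref{thm:local} and \ref{thm:global}, uniformly in $j$.

Hence $(f_j)$ is bounded in $L^p_{loc}$ for every $p<m$. Since $m\ge2$, a subsequence converges weakly in $L^p_{loc}$ for all $1<p<m$. Its limit $f$ satisfies $\ddc u+f\omega\ge0$, which proves (i).

In the compact case, the bound on $|\{f_j>k\}|$ gives $\int_Ef_j\le C_n|X|^{1/m}|E|^{1-1/m}$ for every Borel set $E$. This inequality passes to $f$. Taking $E=\{f>k\}$ proves (ii).
\end{proof}

\begin{remark}\label{rmk:sharp}
By Lemma \ref{lem:touch}, a $k\beta$-p.s.h.\ function differs from $G$ almost everywhere on a ball of volume $ck^{-m}$. So Theorem \ref{thm:local} fails for $p>m$. Likewise, for $u=G$ the function $f$ of Theorem \ref{thm:levi} cannot belong to $L^m_{loc}$. A small multiple of $G$, cut off away from the origin, shows that the exponent in Theorem \ref{thm:global} is optimal on a flat torus. We leave open whether Theorem \ref{thm:local} holds with $p=m$ for unbounded functions.
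\end{remark}

\begin{remark}
Let $w$ be an $m$-convex function on a domain of $\R^n$, in the sense of Trudinger and Wang \cite{TW}. Then $w(\operatorname{Re}z)$ is $m$-s.h. Apply Theorem \ref{thm:levi} and average in $\operatorname{Im}z$. We find that $D^2w+fI\ge0$ for some $f$ which lies in $L^p_{loc}$ for every $p<m$.
\end{remark}

\section{Integration of $m$-s.h.\ functions}

\begin{proof}[Proof of Theorem \ref{thm:skoda}]
The statement is local. We may assume that $\Omega$ contains $\overline B_2$ and that $u$ is a negative $m$-s.h.\ function there, and it is enough to integrate over $B_{1/2}$. Replace $\phi$ by $\max(\phi,a|z|^2-a')$ for suitable constants $a,a'>0$. This leaves $\phi$ unchanged near $\overline B_{1/2}$ and lets us assume that $\phi=a|z|^2-a'$ for $|z|\ge3/4$. With $f$ as in Theorem \ref{thm:levi}, put
$$W(x)=1+\int_{B_2}\frac{f(y)}{|x-y|^{2n-2}}\,dy.$$

{\bf A.} We first show that
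\begin{equation}\label{eq:log}
u_\delta(x)\ge-C_0\,W(x)\log(1/\delta)\qquad\text{for }x\in B_1,\ 0<\delta\le1/2.
\end{equation}
Suppose that $u$ is smooth, and let $N(r)$ be its mean on the sphere $\partial B(x,r)$. Up to a constant, $rN'(r)$ is the average, over the complex lines $L$ through $x$, of $\int_{L\cap B(x,r)}\ddc u$. Since $\ddc u\ge-f\beta$, for $r\le1/2$ we obtain
$$rN'(r)\le\tfrac12N'(\tfrac12)+C\int_{B(x,1/2)}\frac{f(y)}{|x-y|^{2n-2}}\,dy.$$
The numbers $N'(\frac12)$ and $|N(\frac12)|$ are bounded in terms of $\|u\|_{L^1(B_2)}$. Hence $N(r)\ge-CW(x)\log(1/r)$.

For general $u$, apply this to $u_\eta$ and $f*\zeta_\eta$. Since $W$ is superharmonic, $W*\zeta_\eta\le W$, and we can let $\eta\to0$. Averaging in $r$ gives \eqref{eq:log}.

{\bf B.} Next we show that, for some $\tau>0$,
\begin{equation}\label{eq:holder}
\int_{B_1}(u_\delta-u)\,d\mu\le C\delta^\tau,\qquad 0<\delta\le1/2.
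\end{equation}
This is the regularization argument of \cite{DNS}, \cite{DN} and \cite{AK}. The constant will depend only on $\|u\|_{L^1(B_2)}$ and on the H\"older norm of $\phi$. By approximation and Fatou's lemma, we may therefore assume that $u$ and $\phi$ are smooth, with $\phi-a|z|^2$ constant for $|z|\ge13/16$. Put
$$w=u_\delta-u\ge0,\qquad I_j=\int_{B_1}w\,(\ddc\phi)^j\wedge\beta^{n-j}.$$
By \eqref{eq:jensen}, $I_0\le C\delta^2$.

Let $1\le j\le m$ and $T=(\ddc\phi)^{j-1}\wedge\beta^{n-j}$. For $0<\eta\le1/16$, the function $\phi-\phi_\eta$ differs by a constant from a function $\xi$ with compact support in $B_1$ and $|\xi|\le C\eta^\alpha$. Moreover $\ddc\phi_\eta\le C\eta^{\alpha-2}\beta$. Thus
\begin{align*}
I_j&=\int_{B_1}w\,\ddc\phi_\eta\wedge T+\int_{B_1}\xi\,\ddc w\wedge T\\
&\le C\eta^{\alpha-2}I_{j-1}+C\eta^\alpha\int_{B_1}\ddc(u+u_\delta)\wedge T.
\end{align*}
By Stokes' formula, the last integral does not change when $T$ is replaced by $a^{j-1}\beta^{n-1}$. It is therefore bounded. If $I_{j-1}\le C\delta^{\tau}$, the choice $\eta=\delta^{\tau/2}/16$ gives $I_j\le C\delta^{\alpha\tau/2}$. By induction we obtain \eqref{eq:holder}.

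{\bf C.} By \eqref{eq:cln}, the restriction of $\mu$ to $B_1$ gives mass at most $Cr^d$ to every ball of radius $r$, where $d=2n-2m+m\alpha$. We use Adams' trace theorem \cite[Theorem 7.2.2]{AH}: for such a measure, the Newton potential maps $L^p(\R^{2n})$ into $L^{q}(\mu)$ whenever $1<p<n$ and $q=dp/(2n-2p)>p$. Letting $p$ increase to $m$, we find that
$$W\in L^q(B_1,\mu)\qquad\text{for all }q<\frac{dm}{2n-2m}=m+\frac{m^2\alpha}{2(n-m)}.$$
In particular, $W$ is finite $\mu$-almost everywhere.

Let $t\ge1$ and $\delta=e^{-t}$. By \eqref{eq:log}, we have $u_\delta-u>1$ on $B_1\cap\{u<-(C_0t+1)W\}$. By \eqref{eq:holder}, this set has $\mu$-measure at most $Ce^{-\tau t}$. Hence, for some $c>0$,
$$\int_{B_1}e^{-cu/W}\,d\mu<\infty.$$
So $u/W$ has finite moments of all orders with respect to $\mu$. H\"older's inequality completes the proof.
\end{proof}

\begin{remark}
The exponent in Theorem \ref{thm:skoda} is optimal. For $\phi=|z|^\alpha$, the measure $\mu$ is a positive multiple of $|z|^{m(\alpha-2)}\beta^n$. Then $G\in L^q_{loc}(\mu)$ exactly when $q<m+m^2\alpha/(2n-2m)$.
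\end{remark}

\begin{remark}
For $\phi=|z|^2$ the measure $\mu$ is a multiple of Lebesgue measure, and part C applies with $d=2n$. We recover the integrability for $q<nm/(n-m)$ conjectured in \cite{blocki} and proved in \cite{opt}.
\end{remark}

\end{document}
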